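\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}{Question}[section]

\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dr}{\operatorname{DR}}
\newcommand{\cd}{\operatorname{codim}}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\ic}{\operatorname{IC}}
\newcommand{\MHM}{\operatorname{MHM}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
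\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Dbcoh}{D^b_{coh}}
\newcommand{\pnum}{{}^{\mathfrak p}Ih}

\begin{document}
\setcounter{tocdepth}{1}

\title[Perverse-Hodge symmetry with arbitrary singularities]{Perverse-Hodge symmetry for Lagrangian fibrations with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the symmetry $G_{i,k}\cong G_{k,i}$ of perverse-Hodge complexes for every projective Lagrangian fibration of a holomorphic symplectic variety. The total space and the base may both be singular and non-compact, and no symplectic resolution is required. This answers a question of Xin. The symmetry holds separately on each support of the decomposition theorem, and over a quasi-projective base it comes from an action of $\fsl_3$ in the derived category. The main tool is a description of the perverse filtration as a derived socle filtration, which shows that the Poisson bivector lowers it. As an application, we obtain the symmetry for Higgs moduli spaces of every rank and degree over the whole Hitchin base.
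\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{1.1 Symplectic varieties and their fibrations}
Our aim is to determine what survives of the Hodge theory of Lagrangian fibrations when all smoothness assumptions are dropped. Following Beauville \cite{Bea00}, a \emph{(holomorphic) symplectic variety} is a normal complex variety $M$ with a closed non-degenerate two-form $\sigma$ on $M_{\reg}$ that extends to a regular two-form on a resolution. Write $\dim M=2n$.

By a \emph{Lagrangian fibration} we mean a surjective projective morphism $f:M\to B$ onto a variety of dimension $n$, such that $\sigma$ vanishes on the general fiber of $M_{\reg}\to B$. Nothing is assumed about the singularities of $B$. We fix the first Chern class $\ell$ of an $f$-ample line bundle.

\subsection*{1.2 Perverse-Hodge complexes}
Let $\ic_M$ be the intersection cohomology Hodge module. Saito's theory gives a decomposition
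\begin{equation}\label{decomp}
f_*\ic_M(n)\cong\bigoplus_i\cP_i[-i]
\end{equation}
with $\cP_i$ pure of weight $i$. The \emph{perverse-Hodge complexes} of $f$ are
$$G_{i,k}=\gr^F_{-k}\dr(\cP_i)[-i]\in\Dbcoh(B).$$
For smooth $M$ and $B$, the symmetry $G_{i,k}\cong G_{k,i}$ was conjectured by Shen and Yin \cite{SY23} and proved by Schnell \cite{Sch23}. Xin \cite[Theorem 1.2]{Xin25} extended it to the case where $B$ is smooth and $M$ has a symplectic resolution, and asked about the general case \cite[Question 7.1]{Xin25}. Our main theorem answers this question.

\begin{thm}[Perverse-Hodge symmetry, Theorem \ref{symmetry}]\label{introsym}
For every Lagrangian fibration $f:M\to B$ of a symplectic variety and all $i,k\in\ZZ$, we have
$$G_{i,k}\cong G_{k,i}\quad\text{in }\Dbcoh(B).$$
The symmetry also holds one support at a time. Namely, let $\cP_{Z,i}$ be the summand of $\cP_i$ with strict support $Z\subset B$, and put $G_{Z,i,k}=\gr^F_{-k}\dr(\cP_{Z,i})[-i]$. Then
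$$G_{Z,i,k}\cong G_{Z,k,i}.$$
\end{thm}

To our knowledge, the second assertion is new even for smooth $M$ and $B$. We prove it for a larger class of decompositions, see Definition \ref{stable}. The symmetry reflects the following structure, which Schnell discovered in the smooth case.

\begin{thm}[Relative symplectic Hard Lefschetz, Theorems \ref{RSHL} and \ref{sl3}]\label{introRSHL}
The symplectic form induces morphisms $\sigma_1:G_{i,k}\to G_{i+1,k+2}[2]$ which respect the decomposition by supports, and
$$\sigma_1^k:G_{i,-k}\to G_{i+k,k}[2k]$$
is an isomorphism for all $k\ge 0$ and all $i$. If $B$ is quasi-projective, then $\sigma_1$ and the Lefschetz operator $\ell_2:G_{i,k}\to G_{i+2,k+1}[2]$ are the images of two root vectors under a Lie algebra homomorphism
$$\fsl_3(\CC)\to\Ext^*_{\cO_B}(G,G),\qquad G=\bigoplus_{i,k}G_{i,k}.$$
In that case the symmetry can be chosen to interchange $\sigma_1$ and $\ell_2$ up to sign.
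\end{thm}

Passing to global cohomology, we get the identity between perverse numbers and Hodge numbers on intersection cohomology. Felisetti, Shen and Yin \cite{FSY22} proved it for irreducible symplectic varieties with a symplectic resolution, and expected the resolution to be unnecessary.

\begin{cor}[Numerical ``Perverse=Hodge'', Corollary \ref{numerical}]
If $M$ is projective, then $\pnum^{a,b}(f)=Ih^{a,b}(M)$ for all $a,b$.
\end{cor}

\subsection*{1.3 The Poisson bivector and the perverse filtration}
Xin obtains the symmetry by applying Schnell's theorem on a symplectic resolution. In general there is no smooth symplectic model, so we argue directly and do not use Schnell's theorem. There are three steps.

The first is local and preparatory. We check that Xin's support condition for $\ic_M$ holds on every symplectic variety (Proposition \ref{support}). It follows that $\sigma$, and also contraction $\Lambda$ with the Poisson bivector, extend from $M_{\reg}$ to the graded de Rham complexes of $\ic_M$. Together they generate an action of $\fsl_2$.

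The second step shows that $\sigma$ raises the perverse index by at most one, and that its top component respects supports (Proposition \ref{sigmadegree}). Here we use the constructible t-structure on mixed Hodge modules.

The third and main step shows that $\Lambda$ lowers the perverse index by at least one (Proposition \ref{lambdadegree}). Embed $B$ locally in an affine space with coordinates $t_1,\dots,t_N$. We identify the perverse filtration with the derived socle filtration for the exterior algebra on $dt_1,\dots,dt_N$. Since the $t_j$ Poisson commute, $\Lambda$ is a differential operator of order one over this algebra, and the bound follows. The $\fsl_2$-action therefore descends to the graded pieces of the perverse filtration, which gives Hard Lefschetz for $\sigma_1$.

\subsection*{1.4 Moduli of Higgs bundles}
Let $M(r,d)$ be the moduli space of semistable Higgs bundles of rank $r$ and degree $d$ on a smooth projective curve of genus at least $2$. When it is singular, it has a symplectic resolution only if the rank and the genus both equal $2$; see \cite{Tir19} and \cite[\S6]{Xin25}. We can now treat all cases.

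\begin{thm}[Theorem \ref{higgs}]
Theorems \ref{introsym} and \ref{introRSHL} hold for the Hitchin fibration of $M(r,d)$ over the whole Hitchin base, for all $r\ge1$ and $d\in\ZZ$.
\end{thm}

\subsection*{1.5 Connection to other works}
The numerical identity for compact hyperk\"ahler manifolds is due to Shen and Yin \cite{SY22}. The closest predecessors of our main theorem are \cite{Sch23} and \cite{Xin25}. From Schnell we take the idea of letting forms from the base act, of analyzing this action by Koszul duality (the BGG correspondence), and of playing it against the $\fsl_2$-action of $\sigma$. From Xin we take the support condition and its use to extend operators from the regular locus. Our extension functor is Deligne's iterated truncation, cf.\ \cite{AB10}, and Lemma \ref{fibers} is Matsushita's argument \cite{Mat00}.

The local step is close to work of Tighe. He proved symplectic Hard Lefschetz on the intersection cohomology of primitive symplectic varieties with isolated singularities \cite{Tig22}, and on the level of complexes for the power $\sigma^{n-1}$ \cite[Theorem 1.5]{Tig24}. The vanishing \eqref{gap} below is the analogue of his local vanishing theorem for isolated singularities \cite[Theorem 1.2]{Tig24}. Liang \cite[Appendix B]{Lia26} studies the same complexes on conical symplectic singularities, also by combining the symplectic Lefschetz isomorphism with the Hodge-to-de Rham spectral sequence. Every symplectic singularity is formally conical by \cite{XZG26}, but we do not use this.

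The supports in \eqref{decomp} are described by Mauri and Migliorini \cite{MM22} and by de Cataldo, Kim and Schnell \cite{dCKS26} by means of group actions on the fibers. Our arguments do not need such an action.

\subsection*{1.6 Organization}
Sections 2 and 3 collect what we need about Hodge modules and symplectic varieties. Section 4 constructs the extension functor. The main theorems are proved in Section 5, and applied to Higgs bundles in Section 6. Section 7 lists what remains open.

\medskip
\textbf{Notations and set up.} Varieties are irreducible and defined over $\CC$. Coherent sheaves and $\cD$-modules are algebraic unless marked by ``$\an$'', and $\cD$-modules are right modules. Perverse sheaves live in the analytic topology. The derived direct image of mixed Hodge modules is written $f_*$, and we abbreviate $\gr^F_{-p}\dr(K)$ to $\gr^p(K)$.

\section{Preliminaries}

\subsection{Overview of Hodge modules}
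We use the following standard facts from \cite{Sai88,Sai90}.

\begin{enumerate}
\item[(H1)] The exact functors $\gr^p:D^b\MHM(X)\to\Dbcoh(X)$ commute with open restriction and proper direct image. For smooth $X$ we have $\gr^p(\QQ^H_X)=\Omega^p_X[-p]$. If $h:X'\to X$ is a proper morphism of smooth varieties, then $\QQ^H_X\to h_*\QQ^H_{X'}$ induces the pullback of forms; see also \cite{Sai00}.
\item[(H2)] We have $\gr^p(K\boxtimes K')\cong\bigoplus_{a+b=p}\gr^a(K)\boxtimes\gr^b(K')$, functorially and compatibly with proper direct images \cite{MSS11}.
\item[(H3)] We have $R\cH om(\gr^p(\ic_X),\omega_X^\bullet)\cong\gr^{\dim X-p}(\ic_X)$; see also \cite[\S4]{KS21}.
\item[(H4)] The direct image of a polarizable pure Hodge module under a projective morphism is strict as a complex of filtered $\cD$-modules. It is the direct sum of its shifted cohomology modules, and these satisfy the relative Hard Lefschetz theorem.
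\item[(H5)] There is a t-structure on $D^b\MHM(X)$ that lifts the ordinary t-structure on constructible complexes \cite[4.6]{Sai90}, \cite[Appendix C]{Ara13}. We write $\tau^c$ for its truncation functors.
\item[(H6)] Let $j:U\to\overline U$ be the complement of a simple normal crossing divisor in a smooth variety, and let $\VV$ be a polarizable variation of Hodge structure on $U$ with quasi-unipotent local monodromy, placed in degree $0$. Then $\dr(j_!\VV)$ is filtered quasi-isomorphic to the logarithmic de Rham complex of a Deligne extension of $\VV$, which is filtered by subbundles \cite[3.11]{Sai90}.
\end{enumerate}

The next lemma says that graded de Rham classes of the lowest possible degree are detected at points.

\begin{lem}\label{pointwise}
Let $K\in D^b\MHM(X)$ have no constructible cohomology in degrees less than $m$. Then $H^j(X,\gr^p(K))=0$ for $j<m$, and restriction to closed points
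$$H^m(X,\gr^p(K))\to\prod_{x\in X(\CC)}\gr_F^pH^m(i_x^*K)$$
is injective.
\end{lem}

\begin{proof}
Let $K'\to K\to K''$ be a distinguished triangle of objects satisfying the hypothesis. If the conclusion holds for $K'$ and $K''$, then it holds for $K$. This is a diagram chase, using that $H^m(i_x^*K')\to H^m(i_x^*K)$ is injective and that $\gr_F^p$ is exact on mixed Hodge structures.

By Noetherian induction on the support, the localization triangles, (H5) and the weight filtration, we may thus assume $K=j_!\VV[-r]$ with $r\ge m$. Here $j:U\to X$ is a smooth locally closed subvariety and $\VV$ is as in (H6). Factor $j$ through a proper morphism $\overline U\to X$, with $\overline U$ as in (H6). Then $H^*(X,\gr^p(K))$ is the hypercohomology of a complex of vector bundles on $\overline U$ that starts in degree $r$. So it vanishes below degree $r$. A class of degree $r$ is a section of a vector bundle extending $\gr_F^p(\VV\otimes\cO_U)$, and is determined by its values at the points of $U$.
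\end{proof}

\subsection{Graded de Rham complexes}\label{model}
For a variety $X$ of dimension $2n$, put
$$\cC_p=\gr^p(\ic_X)[p-2n],\qquad\cC=\bigoplus_p\cC_p.$$
Thus $\cC_p|_{X_{\reg}}=\Omega^p_{X_{\reg}}$. Let $\pi:\tilde X\to X$ be a projective resolution that is an isomorphism over $X_{\reg}$. By (H4), $\ic_X$ is a direct summand of $\pi_*\QQ^H_{\tilde X}[2n]$. We fix such a splitting, equal to the identity over $X_{\reg}$. It makes $\cC_p$ a direct summand of $R\pi_*\Omega^p_{\tilde X}$.

\begin{lem}\label{range}
\textup{(1)} We have $\cH^j(\cC_p)=0$ unless $p\ge0$, $j\ge 0$ and $p+j\le 2n$.

\textup{(2)} Let $z\in X$ be a scheme point of codimension $h$. The local cohomology $H^j_z(\cC_p)$ vanishes if and only if $\cH^{h-j}(\cC_{2n-p})_z=0$.
\end{lem}

\begin{proof}
The first two inequalities in (1) follow from the splitting. The third holds because the de Rham complex of a module lives in non-positive degrees. By (H3) we have $R\cH om(\cC_p,\omega_X^\bullet)\cong\cC_{2n-p}[2n]$, so (2) is local duality.
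\end{proof}

We will also need an explicit model. Suppose that $X$ is closed in a smooth variety $W$, and let $(\cM,F)$ be the filtered $\cD_W$-module underlying $\ic_X$. The ideal of $X$ annihilates $\gr^F\cM$. The complex $\cC$ is $\bigwedge^\bullet\cT_W\otimes\gr^F\cM$ with the Koszul differential, where $\bigwedge^b\cT_W\otimes\gr^F_m\cM$ lies in $\cC_{-m-b}$ and has degree $m+2n$. In particular it is bounded below.

Contraction with a one-form on $W$ anticommutes with the Koszul differential. Because of the sign in the shift $[p-2n]$, it is a morphism of complexes $\cC_p\to\cC_{p+1}$. Hence $\cC$ is a complex of modules over the sheaf of rings $\Omega^\bullet_W\otimes\cO_X$. Its restriction to $X_{\reg}$ is quasi-isomorphic to $\bigwedge^\bullet\cT_{X_{\reg}}\otimes\omega_{X_{\reg}}\cong\Omega^\bullet_{X_{\reg}}$, on which forms act by wedge product. Here $\Omega^\bullet$ always denotes the exterior algebra, placed in degree $0$. The Lefschetz operator of a line bundle on $W$ acts on $\cC$ through this module structure, as cup product with its class in $H^1(W,\Omega^1_W)$.

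\subsection{Perverse-Hodge complexes and their summands}
Let $f:M\to B$ be a Lagrangian fibration, and fix a decomposition \eqref{decomp} that induces the identity on cohomology. By (H1),
\begin{equation}\label{saito}
Rf_*\cC_{n+k}[n-k]\cong\bigoplus_iG_{i,k}.
\end{equation}
A morphism $\varphi$ between shifts of such objects is a sum of components $\varphi_r$, where $\varphi_r$ raises the index $i$ by $r$. We call $r$ the \emph{perverse degree} of the component. The action of $\ell$ comes from a morphism in $D^b\MHM(B)$, so its components have perverse degree at most $2$. The top one, $\ell_2$, is induced by the Lefschetz operator $\cP_i\to\cP_{i+2}(1)$.

\begin{defn}\label{stable}
A decomposition of Hodge modules $\cP_i=\bigoplus_\alpha\cP_{\alpha,i}$, given for all $i$, is \textbf{stable} if it satisfies the following two conditions.
\begin{enumerate}
\item The Lefschetz operator maps $\cP_{\alpha,i}$ to $\cP_{\alpha,i+2}(1)$.
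\item For every analytic open set $U\subset B$, cup product with $H^1(f^{-1}(U),\QQ)$ maps $\cP_{\alpha,i}|_U$ to $\cP_{\alpha,i+1}|_U$ on the level of perverse sheaves.
\end{enumerate}
We then put $G_{\alpha,i,k}=\gr^F_{-k}\dr(\cP_{\alpha,i})[-i]$.
\end{defn}

The decomposition with a single summand is stable. So is the decomposition by strict support, since intersection complexes with different irreducible supports admit no nonzero morphisms, even over an analytic open set. For any stable decomposition, relative Hard Lefschetz gives isomorphisms
\begin{equation}\label{RHL}
\ell_2^i:G_{\alpha,-i,k}\xrightarrow{\ \simeq\ }G_{\alpha,i,i+k}[2i]\qquad(i\ge0).
\end{equation}

\section{Geometry of symplectic varieties}

Let $(X,\sigma)$ be a symplectic variety of dimension $2n$. It has rational singularities and $\omega_X\cong\cO_X$ \cite{Bea00}. Conversely, a variety with rational singularities and a symplectic form on its regular locus is symplectic \cite[Corollary 1.8]{KS21}.

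Let $\tilde\sigma$ be the extension of $\sigma$ to $\tilde X$. Wedge product with $\tilde\sigma$, composed with the inclusion and projection of \S\ref{model}, defines
\begin{equation}\label{sigmadef}
\sigma:\cC_p\to R\pi_*\Omega^p_{\tilde X}\to R\pi_*\Omega^{p+2}_{\tilde X}\to\cC_{p+2}.
\end{equation}
Over $X_{\reg}$ this is wedge product with $\sigma$.

On $\Omega^\bullet_{X_{\reg}}$, let $\Lambda$ be contraction with the Poisson bivector, and let $\iota_v$ be contraction with a vector field $v$. Write $\theta\mapsto\theta^\sharp$ for the isomorphism $\Omega^1\cong\cT$ given by $\sigma$. With suitable signs, symplectic linear algebra gives
\begin{equation}\label{linalg}
[\sigma,\Lambda]|_{\Omega^p}=p-n,\qquad[\Lambda,\theta\wedge]=\iota_{\theta^\sharp},\qquad[\Lambda,\iota_v]=0.
\end{equation}

The Poisson bracket extends to $\cO_X$ by normality. By Kaledin's theorem \cite[Theorem 2.3]{Kal06}, $X$ has finitely many symplectic leaves. In particular, the set $\Sigma$ of closed points at which all Poisson brackets vanish is finite. We need only a weak form of his product decomposition, with an algebraic slice.

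\begin{lem}\label{slice}
Let $x\in X\setminus\Sigma$ be a closed point. There are a symplectic variety $Y$ of dimension $2n-2$ and an isomorphism of analytic germs $(X,x)\cong(Y,y)\times(\CC^2,0)$.
\end{lem}

\begin{proof}
Choose regular functions $u,v$ vanishing at $x$ with $\{u,v\}(x)\ne0$. Let $Y$ be the subscheme $u=v=0$, and let $y=x$. Recall that if a holomorphic vector field $\xi$ on a germ satisfies $\xi(u)(x)\neq0$, then its flow identifies the germ with $\{u=0\}\times(\CC,0)$ \cite{Ros63}. Apply this first to $\{v,-\}$ and $u$. The vector field $\{u,-\}$ is tangent to $\{u=0\}$, so we can apply it again there, to $\{u,-\}$ and $v$. This gives the product decomposition.

After shrinking $X$, it follows that $Y$ is a normal variety with rational singularities and that $Y_{\reg}=Y\cap X_{\reg}$. We may also assume that $\{u,v\}$ is a unit, and then $\sigma|_{Y_{\reg}}$ is non-degenerate. Hence $Y$ is symplectic.
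\end{proof}

Now let $f:M\to B$ be a Lagrangian fibration. Let $\pi:\tilde M\to M$ be a resolution as above, and put $g=f\circ\pi$.

\begin{lem}\label{fibers}
\textup{(1)} Functions pulled back from $B$ Poisson commute.

\textup{(2)} For every closed point $b\in B$, the image of $\tilde\sigma$ in $\gr_F^2H^2(g^{-1}(b),\CC)$ is zero.

\textup{(3)} We have $R^1f_*\QQ=R^1g_*\QQ$.
\end{lem}

\begin{proof}
(1) At a general point of $M$, the differentials of such functions lie in the annihilator of a Lagrangian subspace. So their brackets vanish generically, hence everywhere.

(2) Since $M$ has rational singularities and $\omega_M\cong\cO_M$, we have $R^2g_*\cO_{\tilde M}\cong R^2g_*\omega_{\tilde M}$. This sheaf is torsion-free by Koll\'ar's theorem \cite[Theorem 2.1]{Kol86}. The complex conjugate of $\tilde\sigma$ is $\bar\partial$-closed, so it defines a section of $(R^2g_*\cO_{\tilde M})^{\an}$. As $\tilde\sigma$ vanishes on the general fiber of $g$, this section is generically zero by base change. Therefore it is zero.

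Let $F'$ be the disjoint union of projective resolutions of the components of $g^{-1}(b)$. By the above, the conjugate of $\tilde\sigma|_{F'}$ has zero class in $H^2(F',\cO_{F'})$. Hence $\tilde\sigma|_{F'}=0$ by Hodge theory. Finally, the kernel of $H^2(g^{-1}(b))\to H^2(F')$ is the part of weight at most $1$, and $\gr_F^2$ of this part is zero \cite[8.2.4, 8.2.5]{Del74}.

(3) Normality gives $\pi_*\ZZ=\ZZ$. The exponential sequence embeds $R^1\pi_*\ZZ$ in $(R^1\pi_*\cO_{\tilde M})^{\an}=0$. Now use the Leray spectral sequence.
\end{proof}

\section{Perverse coherent extensions}

In this section $X$ is a normal variety of dimension $2n$ for which $\ic_X$ is \emph{strongly coherent m-perverse} in the sense of \cite{Xin25}. This means that
\begin{equation}\label{star}
\cd\supp\cH^j(\cC_p)\ge 2j+2\quad\text{for all $j\ge1$ and all $p$.}\tag{$\star$}
\end{equation}
Xin shows that $\cC_p$ is then determined by $\Omega^p_{X_{\reg}}$ \cite[Proposition 4.7]{Xin25}. We need a version that keeps track of module structures over non-commutative rings.

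Put $U_0=X_{\reg}$. For $c\ge1$, let $U_c$ be the largest open set on which $\cH^j(\cC)=0$ for all $j\ge c$. By normality and \eqref{star},
$$U_0\subset U_1\subset\dots\subset U_n=X,\qquad\cd(X\setminus U_{c-1})\ge 2c.$$
Let $j_c:U_{c-1}\to U_c$ be the inclusion. For a sheaf of $\CC$-algebras $\cR$ in the Zariski topology of $X$, define
$$\Phi=\tau_{\le n-1}Rj_{n*}\circ\dots\circ\tau_{\le0}Rj_{1*}:D^+(\cR|_{U_0})\to D^+(\cR).$$
Direct images can be computed with flasque resolutions, so $\Phi$ commutes with restriction of scalars. We say that $\cN\in D^+(\cR)$ is \emph{of intersection type} if it becomes isomorphic to a finite direct sum of complexes $\cC_p$ in the derived category of sheaves of vector spaces.

\begin{prop}\label{extension}
Assume \eqref{star}.
\begin{enumerate}
\item If $\cN$ is of intersection type, then the identity over $X_{\reg}$ extends to an isomorphism $\cN\cong\Phi(\cN|_{X_{\reg}})$ in $D^+(\cR)$.
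\item Restriction to $X_{\reg}$ is fully faithful on objects of intersection type.
\item For any $\cR|_{X_{\reg}}$-module structure on $\Omega^\bullet_{X_{\reg}}$, the object $\Phi(\Omega^\bullet_{X_{\reg}})$ has underlying complex $\cC$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $z$ be a scheme point of $Z=U_c\setminus U_{c-1}$, of codimension $h\ge2c$. For $j\le c$ we have $h-j\ge c$, so $\cH^{h-j}(\cC)_z=0$. Thus $H^j_z(\cC_p)=0$ by Lemma \ref{range}(2). As this holds at all points of $Z$, the depth criterion (see \cite[\S2]{AB10}) shows that the local cohomology sheaves $\cH^j_Z(\cC_p|_{U_c})$ vanish for $j\le c$.

Hence the adjunction morphism $\cN|_{U_c}\to Rj_{c*}(\cN|_{U_{c-1}})$ is an isomorphism on cohomology in degrees at most $c-1$. Its source has no cohomology in higher degrees, so
$$\cN|_{U_c}\cong\tau_{\le c-1}Rj_{c*}(\cN|_{U_{c-1}}).$$
Induction on $c$ gives (1). If $\cN'$ is also of intersection type, then $\cN'|_{U_c}\in D^{\le c-1}$. The displayed formula and adjunction then give $\Hom(\cN'|_{U_c},\cN|_{U_c})=\Hom(\cN'|_{U_{c-1}},\cN|_{U_{c-1}})$, which proves (2). Part (3) follows from (1) with $\cR=\CC$.
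\end{proof}

\begin{cor}\label{sl2}
Let $X$ be a symplectic variety satisfying \eqref{star}. Then $\Lambda$ extends uniquely to morphisms $\cC_p\to\cC_{p-2}$ in $\Dbcoh(X)$, and $[\sigma,\Lambda]=p-n$ on $\cC_p$. Moreover, $\sigma^k:\cC_{n-k}\to\cC_{n+k}$ is an isomorphism for every $k\ge 0$.
\end{cor}

\begin{proof}
These statements hold over $X_{\reg}$. Apply Proposition \ref{extension}(2) with $\cR=\cO_X$.
\end{proof}

The last assertion of the corollary is \cite[Theorem 1.1]{Xin25}.

\section{Proof of the main theorem}

\subsection{Support conditions}
Condition \eqref{star} is proved in \cite[Theorem 5.4]{Xin25} in the presence of a symplectic resolution. It is suggested in \cite[Example 5.1]{Xin25} that it can fail otherwise. In fact it always holds.

\begin{prop}\label{support}
Every symplectic variety $X$ satisfies \eqref{star}.
\end{prop}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. The condition is local in the analytic topology. By (H2), it passes from $Y$ to $Y\times\CC^2$. So Lemma \ref{slice} and the induction hypothesis show that it holds outside the finite set $\Sigma$. We may therefore assume that $X$ is affine and that \eqref{star} holds on $U=X\setminus\{x\}$ for a closed point $x$. Since $x$ has codimension $2n$, it remains to prove that $\cH^j(\cC_p)_x=0$ for $j\ge n$.

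We first claim that
\begin{equation}\label{gap}
\cH^j(\cC_p)=0\quad\text{for }p<j<2n-p.
\end{equation}
In this range $p<n$. Also $H^j_x(\cC_p)=0$ by Lemma \ref{range}, because $(2n-j)+(2n-p)>2n$. Together with Corollary \ref{sl2} for $U$, this shows that the composition
$$H^j(X,\cC_p)\to H^j(U,\cC_p)\xrightarrow{\ \sigma^{n-p}\ }H^j(U,\cC_{2n-p})$$
is injective. But \eqref{sigmadef} is defined on all of $X$, so the composition factors through $H^j(X,\cC_{2n-p})$. This group is zero by Lemma \ref{range}(1), since $X$ is affine and $j>p$. This proves \eqref{gap}.

Next consider the spectral sequence of the Hodge filtration on the stalk at $x$ of the analytic de Rham complex,
$$E_1^{p,j}=\cH^j(\cC_p^{\an})_x\Longrightarrow\cH^{p+j-2n}(\ic_X)_x\otimes\CC.$$
It converges because the filtration is exhaustive and bounded below. Let $p\le n$. The differentials leaving $E_r^{p,2n-p}$ vanish by Lemma \ref{range}(1). Those arriving there start at $E_r^{p',2n-p'-1}$ with $p'=p-r\le n-1$. These terms are zero by \eqref{gap}, since $p'<2n-p'-1$. Thus $E_1^{p,2n-p}=E_\infty^{p,2n-p}$ is a subquotient of $\cH^0(\ic_X)_x\otimes\CC$, which is zero because $\dim X>0$. We obtain
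\begin{equation}\label{edge}
\cH^{2n-p}(\cC_p)_x=0\quad\text{for }p\le n.
\end{equation}

Now let $j\ge n$. If $p+j>2n$, use Lemma \ref{range}(1). If $p+j=2n$, use \eqref{edge}. If $p+j<2n$, then $p<n\le j$ and we use \eqref{gap}. In each case $\cH^j(\cC_p)_x=0$.
\end{proof}

\subsection{The action of the symplectic form}
From now on $f:M\to B$ is a Lagrangian fibration, and we fix a stable decomposition $\cP_i=\bigoplus_\alpha\cP_{\alpha,i}$. The operators $\sigma$ and $\Lambda$ of Corollary \ref{sl2} act on the objects \eqref{saito}. So does $H^2(M,\cO_M)$, by cup product; this will be needed only for the $\fsl_3$-action.

\begin{prop}\label{sigmadegree}
\textup{(1)} We have $\sigma_r=0$ for $r\ge2$.

\textup{(2)} The component $\sigma_1$ is a direct sum of morphisms $G_{\alpha,i,k}\to G_{\alpha,i+1,k+2}[2]$.

\textup{(3)} Cup product with a class in $H^2(M,\cO_M)$ has no components of perverse degree greater than $2$.
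\end{prop}

\begin{proof}
Put $T=g_*\QQ^H_{\tilde M}$, so that $\gr^p(T)=Rg_*\Omega^p_{\tilde M}[-p]$. Each $\cP_{\alpha,i}[-i]$ is a direct summand of $T(n)[2n]$. By \eqref{sigmadef}, the components of $\sigma$ are the components of cup product with $\tilde\sigma\in H^2(B,\gr^2(T))$ between the corresponding summands. The same holds for a class in $H^2(M,\cO_M)=H^2(B,\gr^0(T))$.

Restriction to the diagonal of $\tilde M\times\tilde M$ gives a morphism
$$\mu:T\boxtimes T\to\Delta_*T\quad\text{in }D^b\MHM(B\times B).$$
By (H1) and (H2), it induces the wedge product of forms. More precisely, view a class $s\in H^2(B,\gr^a(T))$ as a morphism $\cO_B\to\gr^a(T)[2]$. Under the adjunction between $L\Delta^*$ and $\Delta_*$, cup product with $s$ corresponds up to sign to
$$\cO_B\boxtimes\gr^p(T)\xrightarrow{\ s\boxtimes1\ }\gr^a(T)[2]\boxtimes\gr^p(T)\xrightarrow{\ \mu\ }\Delta_*\gr^{p+a}(T)[2].$$

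Suppose that $s$ lifts to $H^2(B,\gr^a(\tau^c_{\le d}T))$. Put $P=\cP_{\alpha,i}$ and $Q=\cP_{\beta,i+r}$. By restriction and projection, $\mu$ induces a morphism $\tau^c_{\le d}T\boxtimes P\to\Delta_*Q[-r]$. Equivalently, it induces
\begin{equation}\label{nu}
\nu:\tau^c_{\le d}T\otimes P\to Q[-r]\quad\text{in }D^b\MHM(B).
\end{equation}
If $\nu=0$, then the component of cup product with $s$ from the summand $P$ to the summand $Q$ is zero. The support condition for perverse sheaves shows that the source of $\nu$ lies in perverse degrees at most $d$. Hence $\nu=0$ whenever $r>d$.

By Lemma \ref{pointwise} we have $H^2(B,\gr^0(\tau^c_{\ge3}T))=0$. So every class in $H^2(M,\cO_M)$ lifts with $d=2$, which proves (3). The image of $\tilde\sigma$ in $H^2(B,\gr^2(\tau^c_{\ge2}T))$ vanishes at every closed point, by proper base change and Lemma \ref{fibers}(2). It is therefore zero by Lemma \ref{pointwise}. So $\tilde\sigma$ lifts with $d=1$, which proves (1).

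For (2), take $d=r=1$ and $\alpha\ne\beta$. Then $\nu$ amounts to a morphism of mixed Hodge modules ${}^p\cH^1(\tau^c_{\le1}T\otimes P)\to Q$. Its vanishing can thus be checked on the underlying constructible complexes. There it is adjoint to a morphism
$$\tau_{\le1}Rg_*\QQ\to R\cH om(P,Q)[-1].$$
Since $P$ and $Q$ are perverse, the target has no cohomology sheaves in degrees less than $1$ \cite[2.1.21]{BBD82}. So this morphism is determined by the induced map from $R^1g_*\QQ$ to the sheaf of morphisms $P\to Q$, and that map is given by cup product. It is zero by Lemma \ref{fibers}(3) and Definition \ref{stable}(2).
\end{proof}

Two choices of \eqref{decomp} differ by terms of negative perverse degree. By part (1), $\sigma_1$ is therefore independent of this choice.

\subsection{The action of the Poisson bivector}
In this subsection $B$ is affine. Choose closed embeddings
$$B\subset\Aff=\Aff^N,\qquad M\subset W=\PP^{N'}\times\Aff,$$
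such that $f$ is induced by the projection. Let $t_1,\dots,t_N$ be the coordinates on $\Aff$.

Put $H^{p,q}=H^q(M,\cC_p)$. The \emph{perverse filtration} $P_iH^{p,q}$ is the image of the cohomology of $\gr^p({}^p\tau_{\le i}f_*\ic_M)$. In terms of \eqref{saito},
\begin{equation}\label{Pfil}
P_iH^{n+k,q}=\bigoplus_{i'\le i}H^{q+k-n}(B,G_{i',k}).
\end{equation}

Let $E$ be the exterior algebra over $\CC$ on generators $e_1,\dots,e_N$, regarded as an ungraded ring, and let $\fm\subset E$ be the ideal they generate. Letting $e_j$ act as $dt_j$ in the model of \S\ref{model}, we make $\cC$ a complex of sheaves of $E$-modules. Thus $R\Gamma(M,\cC)\in D^+(E)$.

\begin{defn}
Let $R\in D^+(E)$, and represent it by a bounded below complex $I$ of injective $E$-modules. For $a\ge0$, let $S_aH^q(R)$ be the space of classes represented by a cocycle $x\in I^q$ with $\fm^{a+1}x=0$. Put $S_a=0$ for $a<0$. We call $S_\bullet$ the \textbf{derived socle filtration}.
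\end{defn}

This filtration does not depend on $I$, because $I$ is unique up to $E$-linear homotopy equivalence.

\begin{prop}\label{socle}
The derived socle filtration of $R\Gamma(M,\cC)$ is given by
$$S_aH^q(M,\cC)=\bigoplus_pP_{a+p+q-2n}H^{p,q}.$$
\end{prop}

\begin{proof}
Cover $W$ by the products of $\Aff$ with the standard affine charts of $\PP^{N'}$. Let $(K,F)$ be the total \v Cech complex of the relative de Rham complex $\dr_{W/\Aff}(\cM,F)$. It is a bounded complex of filtered modules over the Weyl algebra $\Gamma(\Aff,\cD_\Aff)$, and it represents the filtered complex underlying $f_*\ic_M$.

Put $L=\gr^FK$. This is a complex of graded $\CC[t_1,\dots,t_N,\xi_1,\dots,\xi_N]$-modules, where $\xi_j$ is the symbol of $\partial_j=\partial/\partial t_j$. Write $L^s_m=\gr^F_mK^s$. By strictness (H4),
\begin{equation}\label{strict}
\gr^F(\tau_{\le i}K)=\tau_{\le i}L.
\end{equation}

Let $V$ be the vector space spanned by the $\partial_j$, so that $\cT_W=(V\otimes\cO_W)\oplus\cT_{W/\Aff}$. The total \v Cech complex of $\cC$ is then
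$$I=\textstyle\bigwedge^\bullet V\otimes_\CC L,\qquad d=\pm\,1\otimes d_L\pm\sum_je_j\otimes\xi_j,$$
where $e_j$ acts on $\bigwedge^\bullet V$ by contraction with $dt_j$. The summand $\bigwedge^bV\otimes L^s_m$ has indices $p=-m-b$ and $q=s+m+2n$. In particular,
\begin{equation}\label{index}
s=b+p+q-2n.
\end{equation}
The $E$-module $\bigwedge^\bullet V$ is free of rank one, and free modules over the Frobenius algebra $E$ are injective. So $I$ is a bounded below complex of injective $E$-modules representing $R\Gamma(M,\cC)$. The elements of $I$ killed by $\fm^{a+1}$ form the subspace $\bigwedge^{\le a}V\otimes L$. This is compatible with the decomposition according to $p$.

Fix $p,q,a$ and put $i=a+p+q-2n$. By \eqref{strict}, $P_iH^{p,q}$ consists of the classes of cocycles in $\bigwedge^\bullet V\otimes\tau_{\le i}L$. By \eqref{index}, such a cocycle lies in $\bigwedge^{\le a}V\otimes L$.

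Conversely, let $x=\sum_{b\le a}x_b$ be a cocycle with indices $(p,q)$, where $x_b\in\bigwedge^bV\otimes L^{i-a+b}$. The component of $dx=0$ in $\bigwedge^aV\otimes L$ reads $(1\otimes d_L)x_a=0$. Hence $x$ lies in $\bigwedge^\bullet V\otimes\tau_{\le i}L$.
\end{proof}

\begin{prop}\label{lambdadegree}
We have $\Lambda(P_iH^{p,q})\subset P_{i-1}H^{p-2,q}$.
\end{prop}

\begin{proof}
Let $E'$ be the exterior algebra on $e_1,\dots,e_N,\iota_1,\dots,\iota_N$. Let $\delta$ be its even derivation with $\delta(e_j)=\iota_j$ and $\delta(\iota_j)=0$. Form the Ore extension
$$A=E'[\lambda;\delta],\qquad\lambda u-u\lambda=\delta(u)\quad(u\in E').$$
It is free as a right $E$-module, with basis the monomials $\lambda^m\iota_{j_1}\cdots\iota_{j_s}$ for $j_1<\dots<j_s$. Hence $A\otimes_E-$ is exact, and injective $A$-modules are injective over $E$.

The algebra $A$ acts on $\Omega^\bullet_{M_{\reg}}$ by
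$$e_j\mapsto dt_j\wedge,\qquad\iota_j\mapsto\iota_{(dt_j)^\sharp},\qquad\lambda\mapsto\Lambda.$$
Indeed, $e_j\iota_k+\iota_ke_j$ acts as multiplication by $\pm\{t_j,t_k\}$, which is zero by Lemma \ref{fibers}(1). The relations involving $\lambda$ are contained in \eqref{linalg}, and the others are clear.

Put $\cN=\Phi(\Omega^\bullet_{M_{\reg}})$, formed in the derived category of sheaves of $A$-modules. By Propositions \ref{support} and \ref{extension}(1), we have $\cN\cong\cC$ in the derived category of sheaves of $E$-modules. Under this isomorphism $\lambda$ acts on cohomology as $\Lambda$, by Proposition \ref{extension}(2) with $\cR=\CC$. Represent $R\Gamma(M,\cN)$ by a bounded below complex $J$ of injective $A$-modules. By the first paragraph, $J$ computes the derived socle filtration of $R\Gamma(M,\cC)$.

Let $x\in J^q$ be a cocycle with $\fm^{a+1}x=0$. If $u\in\fm^{a+2}$, then $\delta(u)\in\sum_j\iota_j\fm^{a+1}$, and so
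$$u\lambda x=\lambda ux-\delta(u)x=0.$$
This shows that $\Lambda S_a\subset S_{a+1}$. Since $\Lambda$ lowers $p$ by two and preserves $q$, the index $a+p+q-2n$ in Proposition \ref{socle} drops by one.
\end{proof}

\subsection{Relative symplectic Hard Lefschetz theorem}
We return to an arbitrary base $B$.

\begin{thm}\label{RSHL}
For every stable decomposition, every $i\in\ZZ$ and every $k\ge0$, the morphism
$$\sigma_1^k:G_{\alpha,i,-k}\to G_{\alpha,i+k,k}[2k]$$
is an isomorphism in $\Dbcoh(B)$.
\end{thm}

\begin{proof}
By Proposition \ref{sigmadegree}(2), it suffices to treat the direct sum over $\alpha$. The morphism is defined globally, and being an isomorphism is a local property. So we may assume that $B$ is affine, and then it suffices to check the statement on hypercohomology.

Fix $q$. The operator $\sigma$ maps $P_iH^{p,q}$ to $P_{i+1}H^{p+2,q}$ by Proposition \ref{sigmadegree}(1). The operator $\Lambda$ maps $P_iH^{p,q}$ to $P_{i-1}H^{p-2,q}$ by Proposition \ref{lambdadegree}. Both therefore induce operators on
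$$\bigoplus_{i,k}\gr^P_iH^{n+k,q}=\bigoplus_{i,k}H^{q+k-n}(B,G_{i,k}),$$
where we used \eqref{Pfil}. The operator induced by $\sigma$ is $\sigma_1$. By Corollary \ref{sl2}, the commutator of the two induced operators is multiplication by $k$ on the summand with indices $(i,k)$.

We obtain a representation of $\fsl_2$ with finitely many weights. It is a direct sum of finite-dimensional representations, so $\sigma_1^k$ maps the weight space of weight $-k$ isomorphically to that of weight $k$. Since $\sigma_1^k$ raises $i$ by exactly $k$, the theorem follows.
\end{proof}

\subsection{Symmetry of perverse-Hodge complexes}

\begin{thm}\label{symmetry}
Let $f:M\to B$ be a Lagrangian fibration of a symplectic variety. For every stable decomposition and all $\alpha,i,k$, we have $G_{\alpha,i,k}\cong G_{\alpha,k,i}$ in $\Dbcoh(B)$.
\end{thm}

\begin{proof}
The isomorphisms of \eqref{RHL} and of Theorem \ref{RSHL}, together with their inverses, give
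$$G_{\alpha,i,k}\cong G_{\alpha,-i,k-i}[-2i]\quad\text{and}\quad G_{\alpha,i,k}\cong G_{\alpha,i-k,-k}[-2k]$$
for all $i,k\in\ZZ$. As in \cite{Sch23}, apply the first, then the second, then the first again:
\[G_{\alpha,i,k}\cong G_{\alpha,-i,k-i}[-2i]\cong G_{\alpha,-k,i-k}[-2k]\cong G_{\alpha,k,i}.\qedhere\]
\end{proof}

We now construct the $\fsl_3$-action. Let $\cE=\Ext^*_{\cO_B}(G,G)$, with the ordinary commutator as Lie bracket. By \eqref{saito}, it agrees with $\Ext^*_{\cO_B}(Rf_*\cC,Rf_*\cC)$ as an ungraded algebra. Let $H_1,H_2\in\cE$ act on $G_{i,k}$ by the scalars $i$ and $k$. The Lefschetz decomposition of the $\cP_{\alpha,i}$ gives an $\fsl_2$-triple $(\ell_2,H_1,Y)$, with $Y:G_{\alpha,i,k}\to G_{\alpha,i-2,k-1}[-2]$.

\begin{thm}\label{sl3}
Assume that $B$ is quasi-projective. Then
$$(\mathsf e_1,\mathsf h_1,\mathsf f_1)=(\ell_2,H_1,Y),\qquad(\mathsf e_2,\mathsf h_2,\mathsf f_2)=(\Lambda_{-1},-H_2,\sigma_1)$$
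satisfy the Chevalley--Serre relations of $\fsl_3(\CC)$, and they respect every stable decomposition. The isomorphisms $G_{\alpha,i,k}\cong G_{\alpha,k,i}$ can be chosen to interchange $\ell_2$ and $\sigma_1$ up to sign.
\end{thm}

\begin{proof}
\emph{Step 1. An element $u\in\cE$ that lowers $k$ by two and commutes with $\sigma_1$ is zero.} Let $\cE$ act on itself by left multiplication, and grade it by the index $k$ of the target. By Theorem \ref{RSHL}, $\cE$ is spanned by elements $\sigma_1^mv$, where $v$ has some degree $-k\le0$ and $\sigma_1^{k+1}v=0$. For such $v$, the element $uv$ has degree $-k-2$ and is killed by $\sigma_1^{k+2}$. So $uv=0$ by Theorem \ref{RSHL}. Thus $u\cE=0$, and $u=0$.

\emph{Step 2. The second triple.} We have $[\sigma,\Lambda]=H_2$ by Corollary \ref{sl2}. Suppose that the top nonzero component $\Lambda_r$ of $\Lambda$ has $r\ge0$. Taking components of perverse degree $r+1$ gives $[\sigma_1,\Lambda_r]=0$, contradicting Step 1. Hence $\Lambda_r=0$ for $r\ge0$, and $[\sigma_1,\Lambda_{-1}]=H_2$. Let $\varepsilon_\alpha$ be the projector onto the summand with index $\alpha$. It commutes with $\sigma_1$ and $H_2$, so $[\Lambda_{-1},\varepsilon_\alpha]=0$ by Step 1.

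\emph{Step 3. Two identities on $M$.} Since $M$ is quasi-projective, we can embed it as a closed subvariety of a smooth variety $W$ to which the line bundle defining $\ell$ extends. Let $j:M_{\reg}\to M$ be the inclusion, and consider the sheaf of $\cO_M$-algebras
$$\cA=j_*\cE nd_{\cO}(\Omega^\bullet_{M_{\reg}}).$$
By Proposition \ref{extension}, $\cC\cong\Phi(\Omega^\bullet_{M_{\reg}})$ is represented by a complex of $\cA$-modules, compatibly with the $\Omega^\bullet_W\otimes\cO_M$-module structure of \S\ref{model}. Cup product then gives an algebra homomorphism
$$H^*(M,\cA)\to\Ext^*_{\cO_M}(\cC,\cC).$$
The operators $\sigma$ and $\Lambda$ come from $H^0(M,\cA)$. The operator $\ell$ comes from the Chern class $c\in H^1(M,j_*\Omega^1_{M_{\reg}})$, through $\theta\mapsto\theta\wedge$. Since $\sigma$ commutes with $\theta\wedge$, we have $[\ell,\sigma]=0$.

By \eqref{linalg}, $[\Lambda,\ell]$ is the image of $c$ under $\theta\mapsto\iota_{\theta^\sharp}$. Exchanging the factors in a cup product of two classes of degree one introduces a minus sign. Therefore $[\ell,[\Lambda,\ell]]$ is the image of $c\cup c\in H^2(M,(j_*\Omega^1_{M_{\reg}})^{\otimes2})$ under the anticommutator map
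$$\theta\otimes\eta\mapsto(\theta\wedge)\circ\iota_{\eta^\sharp}+\iota_{\eta^\sharp}\circ(\theta\wedge)=\theta(\eta^\sharp)\in\cO_M\subset\cA.$$
So $[\ell,[\Lambda,\ell]]$ is cup product with a class in $H^2(M,\cO_M)$.

\emph{Step 4. The relations.} Push these two identities forward to $B$ and take components of perverse degree $3$. By Step 2 and Proposition \ref{sigmadegree}, we get
$$[\ell_2,\sigma_1]=0,\qquad[\ell_2,[\ell_2,\Lambda_{-1}]]=0.$$
Under the adjoint action of either triple, $\cE$ has finitely many weights, so it is a sum of finite-dimensional representations. For the first triple, $\Lambda_{-1}$ has weight $-1$. The second equation says that it is a lowest weight vector, that is, $[Y,\Lambda_{-1}]=0$. Thus $[\mathsf e_1,\mathsf f_2]=[\mathsf e_2,\mathsf f_1]=0$.

The relations involving $\mathsf h_1$ and $\mathsf h_2$ follow from the way the operators shift $(i,k)$. For $a\ne b$, the elements $\mathsf e_b$ and $\mathsf f_b$ are then lowest and highest weight vectors, of weights $-1$ and $1$, for the $a$-th triple. This gives the Serre relations $[\mathsf e_a,[\mathsf e_a,\mathsf e_b]]=[\mathsf f_a,[\mathsf f_a,\mathsf f_b]]=0$.

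\emph{Step 5. The symmetry.} The root vector $[\mathsf e_1,\mathsf e_2]$ shifts $(i,k)$ by $(1,-1)$, and its coroot is $H_1-H_2$. The corresponding triple $(\mathsf e,\mathsf h,\mathsf f)$ lies in $\Hom(G,G)$. Its Weyl element $\exp(\mathsf e)\exp(-\mathsf f)\exp(\mathsf e)$ maps $G_{\alpha,i,k}$ isomorphically to $G_{\alpha,k,i}$. It exchanges the roots $(2,1)$ and $(1,2)$, and hence their root vectors $\ell_2$ and $\sigma_1$ up to sign.
\end{proof}

\subsection{Numerical ``Perverse=Hodge''}
Assume that $M$ is projective, so that $B$ is proper. A stable decomposition splits the Hodge structure $IH^m(M)$ into the summands
$$IH^m_\alpha=\bigoplus_iH^{m-2n-i}(B,\cP_{\alpha,i})(-n).$$
Their perverse numbers and Hodge numbers are
$$\pnum_\alpha^{a,b}=\dim H^{b-n}(B,\cP_{\alpha,a-n}),\qquad Ih_\alpha^{a,b}=\dim\gr_F^aIH_\alpha^{a+b}.$$
The sums over $\alpha$ are the usual invariants $\pnum^{a,b}(f)$ and $Ih^{a,b}(M)$.

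\begin{cor}\label{numerical}
We have $\pnum_\alpha^{a,b}=Ih_\alpha^{a,b}$ for all $\alpha,a,b$.
\end{cor}

\begin{proof}
By (H1), $H^j(B,G_{\alpha,i,k})=\gr_F^kH^{j-i}(B,\cP_{\alpha,i})$. Take $i=a-n$ and $j=a+b-2n$. Then Theorem \ref{symmetry} gives
\[\pnum_\alpha^{a,b}=\sum_k\dim H^j(B,G_{\alpha,i,k})=\sum_k\dim H^j(B,G_{\alpha,k,i})=Ih_\alpha^{a,b}.\qedhere\]
\end{proof}

\section{Singular Higgs moduli spaces}

Let $C$ be a smooth projective curve of genus at least $2$, and consider the Hitchin morphism
$$\chi:M(r,d)\to A_r=\bigoplus_{m=1}^rH^0(C,\omega_C^{\otimes m}).$$
In \cite[Theorem 1.5]{Xin25}, symplectic Hard Lefschetz is obtained over the locus of reduced spectral curves, and the symmetry is obtained when there is a symplectic resolution. Neither restriction is needed.

\begin{thm}\label{higgs}
For all $r\ge1$ and $d\in\ZZ$, the perverse-Hodge complexes of $\chi$ satisfy
$$G_{Z,i,k}\cong G_{Z,k,i}\quad\text{in }\Dbcoh(A_r)$$
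for every support $Z$, and hence $G_{i,k}\cong G_{k,i}$. They also satisfy the relative symplectic Hard Lefschetz theorem and carry the $\fsl_3$-action of Theorem \ref{sl3}.
\end{thm}

\begin{proof}
The space $M(r,d)$ is a quasi-projective symplectic variety; see \cite{BS21,Tir19} and \cite[\S6]{Xin25}. The morphism $\chi$ is proper \cite{Nit91}, hence projective. It is surjective, and its general fiber is Lagrangian \cite{Hit87}. So Theorems \ref{RSHL}, \ref{symmetry} and \ref{sl3} apply.
\end{proof}

\section{Further questions}

Our results concern projective morphisms of algebraic varieties. In the smooth case, Schnell \cite{Sch23} also treats K\"ahler manifolds, which we do not cover.

\begin{ques}
Does Theorem \ref{introsym} hold for proper Lagrangian fibrations of singular K\"ahler symplectic spaces, or for proper algebraic ones that are not projective?
\end{ques}

Projectivity is used for the explicit complex in Proposition \ref{socle}. Proposition \ref{sigmadegree} relies on the derived category of algebraic mixed Hodge modules.

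\begin{ques}
For smooth $M$ and $B$, Schnell lifts the symmetry to the derived category of graded $\Omega_B^\bullet$-modules. Is there such a lift in general, over the algebra of reflexive forms on a normal base?
\end{ques}

\end{document}
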